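\documentclass[a4paper,leqno]{article}
\usepackage[a4paper,centering,vscale=0.77,hscale=0.77]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{Assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\dd}{{\rm d}}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Sch}{\mathfrak S}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Aff}{\mathrm{Aff}}

\begin{document}

\title{Mixing for the 2D Navier-Stokes equations with no-slip boundary conditions: multiplicative noise and viscosity-independent forcing}
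\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the stochastic Navier-Stokes equations in a smooth bounded plane domain with no-slip boundary conditions. For a Lipschitz multiplicative noise acting on sufficiently many low modes, we prove uniqueness of the invariant measure and mixing under the same condition on the viscosity that gives existence. The rate is stretched exponential for a noise of sublinear growth and polynomial for a noise of linear growth. When the noise is additive, or additive plus linear, and the deterministic force lies in the range of the additive part, the number of forced modes can be chosen to depend on the domain alone. In the additive case this gives exponential mixing for every viscosity with a fixed finite set of forced modes. The main step is deterministic: in every smooth bounded domain, finitely many Stokes eigenfunctions generate a dense subspace through the nonlinear term.
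\end{abstract}

\noindent\textbf{Keywords:} stochastic Navier-Stokes equations, no-slip boundary conditions, multiplicative noise, mixing, hypoellipticity, saturation.\\
\textbf{MSC}: 35Q30, 35R60, 37A25, 60H15, 93B05.

\tableofcontents

\section{Introduction}

Ergodic results for randomly forced fluids with degenerate noise are of two kinds. In the \emph{effectively elliptic} setting the noise acts on all the unstable directions, so the number of forced modes grows as the viscosity decreases. In the \emph{hypoelliptic} setting a fixed set of modes is forced and the nonlinearity spreads the randomness. We consider both settings for the system
\begin{equation}\label{NS}
\begin{cases}
\dd u+[-\nu\Delta u+(u\cdot\nabla)u+\nabla p]\,\dd t=f\,\dd t+G(u)\,\dd W & \text{in } D,\\
\nabla\cdot u=0 \ \text{ in } D,\qquad u=0\ \text{ on }\partial D,
\end{cases}
\end{equation}
where $D\subset\mathbb R^2$ is bounded and connected, with $C^\infty$ boundary.

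In the effectively elliptic setting, exponential mixing is known for additive noise (see \cite{KuS,BKS}) and for bounded multiplicative noise \cite{Od}. Ferrario and Zanella \cite{FZ} treated unbounded coefficients by the generalized couplings of \cite{GHMR,KS}; see also their survey \cite{FZ2}. Suppose that $G(u)$ grows like $\tilde K_3\|u\|_H$, and let $\lambda_1$ be the first Stokes eigenvalue. An invariant measure exists if $2\nu\lambda_1>\tilde K_3^2$ \cite{FG,FZ}. The main theorem of \cite{FZ} gives uniqueness if $2\nu\lambda_1>3\tilde K_3^2$, and asymptotic stability, without a rate, if $2\nu\lambda_1>11\tilde K_3^2$. Polynomial rates for unbounded $G$ were predicted in \cite[Remark 3.7]{Od} and left open in \cite{FZ}. Our first theorem removes both additional restrictions on $\nu$ and provides rates.

That theorem still requires a number of forced modes which depends on $\nu$ and on the size of the forces. On the torus, Hairer and Mattingly \cite{HM1,HM2} removed this dependence for additive noise; see \cite{DP} for a degenerate multiplicative noise. They use the explicit interactions of Fourier modes, which show that a few modes are \emph{saturating} in the sense of Agrachev and Sarychev \cite{AS}. Saturating sets are also known for particular domains with slip conditions \cite{PR,Ro}, and these papers point to the no-slip case as open. The recent work \cite{LXZ} covers general simply connected domains and localized noise, with slip conditions and a number of modes depending on the size of the noise. To our knowledge, no analogue of the Hairer-Mattingly theorem was available with no-slip conditions. Our second theorem provides one in every smooth bounded domain, and allows a linear multiplicative term.

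The main new ingredient is a proof of saturation which uses no formula for the eigenfunctions. We study the projection $Q$ onto the vorticities orthogonal to everything generated by the first $M$ modes. It commutes, up to compact operators, with transport by each forced mode, and this forces it to be Hilbert-Schmidt away from the boundary. Near the boundary the transport degenerates, and the compact term becomes as large as the main one. There we use a trace identity in which the critical terms have a favourable sign. The resulting inequalities imply $Q=0$ for large $M$.

The probabilistic arguments adapt known ideas. We use the Foias-Prodi estimate in expectation of \cite{Od,FZ}, and couplings that are restarted after each failure, as in \cite{KuS,DO,Od}. The passage from saturation to dense range of the Malliavin derivative by quadratic variations goes back to \cite{MP}. The regularized control is that of \cite{HM1}. The fact that dense range and compactness suffice to build a contracting coupling was exploited in \cite{KNS} for bounded noise and in \cite{LLL} for white noise.

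Section \ref{setting} states the results and Section \ref{prelim} recalls the basic estimates. Section \ref{saturation} proves saturation and Section \ref{ergodic} proves mixing. Section \ref{final} describes what remains open. The appendices contain a tail estimate and the proof of a technical lemma.

\section{Setting and main results}\label{setting}

Let $H$ and $V$ be the closures in $L^2$ and $H^1$ of the smooth, compactly supported, divergence-free fields, with $\|u\|_V=\|\nabla u\|_{L^2}$. Let $\Pi$ be the Leray projection and $A=-\Pi\Delta$ the Stokes operator, with eigenvalues $\lambda_1\le\lambda_2\le\cdots$ and orthonormal eigenfunctions $e_k$. We write $P_M$ for the projection onto the span of $e_1,\dots,e_M$, and set
\[
B(u,v)=\Pi(u\cdot\nabla v),\qquad \tilde B(u,v)=B(u,v)+B(v,u).
\]
Given $f\in V^*$ and a cylindrical Wiener process $W$ on a separable Hilbert space $U$, system \eqref{NS} becomes
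\begin{equation}\label{NSabs}
\dd u+[\nu Au+B(u,u)]\,\dd t=f\,\dd t+G(u)\,\dd W,\qquad u(0)=x\in H.
\end{equation}
We keep the labels of \cite{FZ} for the assumptions.

\begin{Assumption}\
\begin{itemize}
\item[\bf(G1)] $G:H\to L_{HS}(U,H)$ is Lipschitz, with constant $L_G$.
\item[\bf(G2)] One of the following holds for all $u\in H$:

(i) $\|G(u)\|_{L_{HS}}\le K_1$, in which case we put $\gamma=0$;

(ii) $\|G(u)\|_{L_{HS}}\le K_2+\tilde K_2\|u\|_H^\gamma$, with $\gamma\in(0,1)$;

(iii) $\|G(u)\|_{L_{HS}}\le K_3+\tilde K_3\|u\|_H$, and $\nu>\tilde K_3^2/(2\lambda_1)$.
\item[\bf(G3)] There is a bounded measurable map $g:H\to L(H,U)$ with $G(u)g(u)=P_M$ for all $u\in H$.
\end{itemize}
\end{Assumption}

Note that the existence condition on $\nu$ is included in (G2)(iii). Let $P_t$ be the transition semigroup, and $\|\cdot\|_*$ the dual of the bounded Lipschitz norm on $H$.

\begin{definition}\label{defmix}
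Assume (G1) and (G2). We call \eqref{NSabs} \emph{mixing} if it has a unique invariant probability measure $\mu$ and
\[
\|P_t^*\delta_x-\mu\|_*\le C(1+\|x\|_H^2)\,\varrho(t),\qquad x\in H,\ t\ge0,
\]
where
\[
\varrho(t)=\begin{cases}
\exp(-ct^{1-\gamma})\ \text{ for some } c>0, & \text{under (G2)(i) or (ii)},\\[1mm]
(1+t)^{-p}\ \text{ for any } 0<p<\frac{\nu\lambda_1}{\tilde K_3^2}-\frac12, & \text{under (G2)(iii)}.
\end{cases}
\]
The constant $C$ may depend on $p$.
\end{definition}

\begin{theorem}\label{thmA}
Assume (G1) and (G2). There is an integer $\bar N$, depending only on $D$, $\nu$, $\|f\|_{V^*}$, $L_G$ and the constants in (G2), such that \eqref{NSabs} is mixing whenever (G3) holds with $M\ge\bar N$.
\end{theorem}

The second result concerns the equation
\begin{equation}\label{NSlin}
\dd u+[\nu Au+B(u,u)]\,\dd t=f\,\dd t+\Sigma\,\dd W+\sigma u\,\dd\beta,
\end{equation}
where $\beta$ is a real Brownian motion independent of $W$. It has the form \eqref{NSabs} on $U\times\mathbb R$, with $L_G=\tilde K_3=|\sigma|$. For $\sigma=0$ it satisfies (G2)(i).

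\begin{theorem}\label{thmB}
There is an integer $N_D$, depending only on $D$, with the following property. Let $\nu>0$, $\sigma^2<2\nu\lambda_1$ and $\Sigma\in L_{HS}(U,V)$. If $P_{N_D}H\subseteq\operatorname{Im}\Sigma$ and $f\in\operatorname{Im}\Sigma$, then \eqref{NSlin} is mixing. In particular, for $\sigma=0$ it is exponentially mixing for every $\nu>0$.
\end{theorem}

The integer $N_D$ comes from the next theorem. Let $\mathcal S_M$ be the smallest vector subspace of $H\cap C^\infty(\overline D)$ which contains $P_MH$ and is stable under $\tilde B(a,\cdot)$ for every $a\in P_MH$.

\begin{theorem}\label{thmS}
There is an integer $N_D$ such that $\mathcal S_{N_D}$ is dense in $H$.
\end{theorem}

\begin{remark}
Theorem \ref{thmA} contains the main theorem of \cite{FZ}. Its case (G2)(i) is due to Odasso \cite{Od}, and is included because the proof is the same.
\end{remark}

\section{Well posedness and preliminary estimates}\label{prelim}

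Assume (G1) and (G2). The facts up to \eqref{FP} are taken from \cite[Sections 3, 4.1, 5.1 and Lemma A.1]{FZ}. Equation \eqref{NSabs} has a unique strong solution with paths in $C([0,\infty);H)\cap L^2_{loc}(0,\infty;V)$. Its semigroup is Feller and has an invariant measure. For some $a_0,b_0>0$,
\begin{equation}\label{energy}
\dd\|u\|_H^2+a_0\|u\|_V^2\,\dd t\le b_0\,\dd t+\dd(\text{martingale}).
\end{equation}
Set
\[
I(t)=\int_0^t\big(L_G^2+\nu^{-1}\|u(s)\|_V^2\big)\,\dd s.
\]
Let $\tilde v$ solve the \emph{nudged equation}, that is \eqref{NSabs} with another initial datum and the additional drift $\frac12\nu\lambda_NP_N(u-\tilde v)$. Then
\begin{equation}\label{FP}
e^{\nu\lambda_Nt-I(t)}\|u(t)-\tilde v(t)\|_H^2\quad\text{is a supermartingale.}
\end{equation}
With $N=0$ and $\lambda_0=0$, this also holds for two solutions of \eqref{NSabs} driven by the same noise.

By \eqref{energy}, $\E\|u(t)\|_H^2\le e^{-a_0\lambda_1t}\|x\|_H^2+b_0/(a_0\lambda_1)$, so invariant measures have a finite second moment. Let $\mathbb B$ be the closed ball of $H$ centred at $0$ with radius $R$, where $R^2=8(b_0+1)/(a_0\lambda_1)$. Outside $\mathbb B$ the drift of $1+\|u\|_H^2$ is at most $-c(1+\|u\|_H^2)$. Hence
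\begin{equation}\label{return}
\tau=\inf\{t\ge1:u(t)\in\mathbb B\}\quad\text{satisfies}\quad \E_xe^{c\tau}\le C(1+\|x\|_H^2).
\end{equation}
The rates of mixing are determined by the tail
\[
F(s)=\sup_{x\in\mathbb B}\Pp_x\big(\tau+I(\tau)>s\big).
\]

\begin{lemma}\label{tail}
Under (G2)(i) or (ii), $F(s)\le C\exp(-cs^{1-\gamma})$. Under (G2)(iii), $F(s)\le C_qs^{-q}$ for every $1<q<\frac12+\nu\lambda_1/\tilde K_3^2$. The constants depend only on $q$ and on the parameters listed in Theorem \ref{thmA}.
\end{lemma}

The proof is in Appendix \ref{appA}.

\section{Saturation by the first Stokes modes}\label{saturation}

In this section we prove Theorem \ref{thmS}. Constants $C$ do not depend on $M$, and $o(1)$ refers to $M\to\infty$.

We work with operators on $L^2=L^2(D)$, and identify bounded functions with multiplication operators. The Schatten classes are $\Sch_p$, with norms $\|\cdot\|_p$, and $s_k$ denotes singular values; see \cite{Si}. The embedding $H^r(D)\subset L^2$ has $s_k\le Ck^{-r/2}$. In particular, every bounded operator $L^2\to H^1$ belongs to $\Sch_3$.

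Let $d$ be the distance to $\partial D$, $\mathbf n$ the outer normal, $\mathbf t=(-\mathbf n_2,\mathbf n_1)$ and $\nabla^\perp=(-\partial_2,\partial_1)$. For functions on $\partial D$, a prime denotes the derivative along $\mathbf t$. We write $\Delta^{-1}$ for the inverse of the Dirichlet Laplacian, and $\omega_a=\curl a$. If $a\in V$ is smooth and $\alpha=\omega_a|_{\partial D}$, its stream function is $\text{const}+\frac12\alpha d^2+O(d^3)$ near each boundary component. So, near $\partial D$,
\begin{equation}\label{expansion}
a=a^{(1)}d\,\mathbf t+a^{(2)}d^2\,\nabla d,\qquad a^{(i)}\text{ smooth},\qquad (a^{(1)},a^{(2)})|_{\partial D}=(-\alpha,\tfrac12\alpha').
\end{equation}

\subsection{The vorticity formulation}

Let $\mathcal C$ be the space of smooth fields in $H$ with zero circulation along every component of $\partial D$. The curl is a bijection from $\mathcal C$ onto the smooth functions of mean zero. Its inverse is $\omega\mapsto\nabla^\perp(\Delta^{-1}\omega+\sum_ic_ih_i)$, where the $h_i$ are the harmonic measures of the boundary components and the $c_i$ are linear combinations of the numbers $\langle\omega,h_j\rangle$.

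Let $\Aff$ be the space of affine functions. For smooth $a\in V$ and $b\in H$, the fields $a$ and $a\cdot\nabla b+b\cdot\nabla a$ vanish on $\partial D$ and have integral zero. Hence $\mathcal S_M\subset\mathcal C$ and $\curl\mathcal S_M\perp\Aff$. Define $\mathsf L_a$ on smooth functions by
\[
\mathsf L_a|_{\Aff}=0,\qquad \mathsf L_a\omega_b=\curl\tilde B(a,b)=a\cdot\nabla\omega_b+b\cdot\nabla\omega_a\quad(b\in\mathcal C,\ \omega_b\perp\Aff).
\]
Then
\begin{equation}\label{La}
\mathsf L_a=X_a+T_a,\qquad X_a=a\cdot\nabla,\qquad T_a\omega=\nabla^\perp\Delta^{-1}\omega\cdot\nabla\omega_a+F_a\omega,
\end{equation}
where $F_a$ has finite rank and a kernel in $C^\infty(\overline D\times\overline D)$. We have $T_a\in\Sch_3$. The unitary group $e^{tX_a}$ is composition with the flow $\Phi_t$ of $a$, and $\mathsf L_a$ generates a strongly continuous group on every $H^k(D)$.

The space $\mathcal N_M=\curl\mathcal S_M+\Aff$ is stable under $\mathsf L_a$ for $a\in P_MH$. Let
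\[
Q=\text{the orthogonal projection of $L^2$ onto }\mathcal N_M^\perp.
\]
It suffices to show that $Q=0$ for large $M$. Indeed, $\curl\mathcal S_M$ is then dense in $\Aff^\perp$, and inverting the curl shows that the closure of $\mathcal S_M$ contains every $e_k$.

We use the Hilbert space
\[
\mathcal Y=H^1_0+H^2=\{g\in H^1(D):g|_{\partial D}\in H^{3/2}(\partial D)\}.
\]
Let $\Lambda\in\Sch_3$ be the positive operator with $\|\Lambda\omega\|_{L^2}=\|\omega\|_{\mathcal Y^*}$. The proof compares two quantities, which are a priori possibly infinite:
\[
\mathscr T=\|d^{1/2}Q\|_2^2,\qquad \mathscr E=\|\Lambda Q\|_2^2=\|Q\|^2_{L_{HS}(\mathcal Y,L^2)}.
\]

\begin{lemma}\label{density}
(i) The $C^3(\overline D)$-closure of $\bigcup_MP_MH$ contains all the smooth compactly supported divergence-free fields. For every $\alpha\in C^\infty(\partial D)$, it contains a smooth $a\in V$ with $\omega_a|_{\partial D}=\alpha$.

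(ii) $\bigcup_M\mathcal N_M$ is dense in $\mathcal Y$. In particular $Q\to0$ strongly and, whenever $\mathscr E<\infty$,
\begin{equation}\label{fixed}
\|Qg\|_{L^2}^2\le\operatorname{dist}_{\mathcal Y}(g,\mathcal N_M)^2\,\mathscr E=o(1)\,\mathscr E\qquad\text{for each fixed } g\in\mathcal Y.
\end{equation}
\end{lemma}

\begin{proof}
(i) Compactly supported fields lie in every $\mathcal D(A^k)$, so for them $P_Ma\to a$ in $C^\infty(\overline D)$. Given $\alpha$, take a harmonic function $h$ with zero flux through each boundary component, such that $h-\alpha$ is locally constant on $\partial D$. Then $\nabla^\perp h$ is a gradient. Choose a smooth $\psi$ with
\[
\psi=\partial_{\mathbf n}\psi=0,\qquad\Delta\psi=\alpha,\qquad\partial_{\mathbf n}\Delta\psi=\partial_{\mathbf n}h\qquad\text{on }\partial D,
\]
and let $a=\nabla^\perp\psi$. Then $Aa=-\nabla^\perp(\Delta\psi-h)\in V$, so $A^2a$ is a smooth element of $H$. Such elements lie in $\mathcal D(A^\theta)$ for $\theta<1/4$ \cite{FM}. Thus $P_Ma\to a$ in $\mathcal D(A^{2+1/8})\subset C^3(\overline D)$.

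(ii) Let $\ell\in\mathcal Y^*$ annihilate every $\mathcal N_M$, and let $h$ be its restriction to $C_c^\infty(D)$. For $a=\nabla^\perp\psi$ with $\psi\in C_c^\infty(D)$, it annihilates $\omega_a$ and $a\cdot\nabla\omega_a$. So $h$ is harmonic and $\int\nabla\nabla^\perp h:a\otimes a=0$. Taking $\psi=k^{-1}\varphi(x)\sin(k\xi\cdot x)$ and letting $k\to\infty$, we find that the symmetric part of $\nabla\nabla^\perp h$ vanishes. Together with $\Delta h=0$, this gives $h\in\Aff$.

Now $\ell-\langle h,\cdot\rangle$ annihilates $H^1_0$ and the vorticities constructed in (i), whose boundary values are dense in $H^{3/2}(\partial D)$. Hence $\ell=\langle h,\cdot\rangle$. Since $\ell(h)=0$, we get $\ell=0$.
\end{proof}

The next lemma is proved in Appendix \ref{appB}.

\begin{lemma}\label{invariance}
For $a\in P_MH$ and $t\in\mathbb R$ we have $Qe^{t\mathsf L_a}(1-Q)=0$.
\end{lemma}

Since $t^{-1}(e^{t\mathsf L_a}-e^{tX_a})\to T_a$ strongly as $t\to0$, the lemma gives $t^{-1}Qe^{tX_a}(1-Q)\to-QT_a(1-Q)$. Using also the adjoint relation, we see that $t^{-1}[e^{tX_a},Q]$ converges weakly to
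\begin{equation}\label{Ra}
R_a=(1-Q)T_a^*Q+QT_a(1-Q)=T_a^*Q+Q\big(QT_a(1-Q)-T_a^*Q\big).
\end{equation}
Therefore
\begin{equation}\label{comm}
e^{tX_a}Qe^{-tX_a}=Q+\int_0^te^{sX_a}R_ae^{-sX_a}\,\dd s.
\end{equation}
In terms of the distribution kernels $q$ of $Q$ and $r_a$ of $R_a$, this says
\begin{equation}\label{kernel}
\big(a(x)\cdot\nabla_x+a(y)\cdot\nabla_y\big)q(x,y)=r_a(x,y).
\end{equation}

\subsection{An interior estimate}

\begin{proposition}\label{interior}
For all large $M$, $\one_{\mathcal K}Q\in\Sch_2$ and $\one_{\mathcal K}T_a^*Q,\ \one_{\mathcal K}R_a\in\Sch_2$ for every compact $\mathcal K\subset D$ and every $a\in P_MH$. For each fixed $\mathcal K$,
\[
\|\one_{\mathcal K}Q\|_2^2\le C\mathscr E+o(1)\,\mathscr T.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the derivatives controlled by \eqref{kernel}.} Fix $x_0\in D$, and let $\mathfrak{sl}_2$ be the space of traceless matrices. By Lemma \ref{density}(i) and \eqref{expansion}, the following maps on $\bigcup_MP_MH$ are onto:
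\begin{align*}
a&\mapsto(a(x_0),\nabla a(x_0))\in\mathbb R^2\times\mathfrak{sl}_2,\\
a&\mapsto(a(x_0),a(y))\in\mathbb R^4,&&y\in D\setminus\{x_0\},\\
a&\mapsto(a(x_0),a^{(1)}(y),a^{(2)}(y))\in\mathbb R^4,&&y\in\partial D.
\end{align*}
Near $(x_0,x_0)$ the vector field in \eqref{kernel} equals $a(y)\cdot(\nabla_x+\nabla_y)+Y_a(x-y)\cdot\nabla_x$, with the matrix $Y_a=\int_0^1\nabla a(y+s(x-y))\,\dd s\in\mathfrak{sl}_2$. By compactness of $\overline D$, there are an integer $M_0$ and a disc $O\Subset D$ centred at $x_0$ such that the following are linear combinations, with smooth coefficients, of the fields in \eqref{kernel} for $a=e_1,\dots,e_{M_0}$:
\begin{itemize}
\item $\nabla_x+\nabla_y$ and $Y(x-y)\cdot\nabla_x$, for $Y\in\mathfrak{sl}_2$, near $\overline O\times\overline O$;
\item $\nabla_x$, near each point of $\overline O\times\overline D$ off the diagonal.
\end{itemize}
We may also assume that $e_1,\dots,e_{M_0}$ span $\mathbb R^2$ at every point of $D$; near $\partial D$ this follows from \eqref{expansion}. Their flows then generate a transitive group on $D$.

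From now on $M\ge M_0$, and sums over $k$ run up to $M_0$. Fix concentric discs $O_1\Subset O_2\Subset O$ and $\theta\in C_c^\infty(O_1)$ with $\int\theta=1$. For a bounded function $\zeta$, \eqref{comm} gives
\[
\|(\zeta\circ\Phi_t)Q\|_p\le\|\zeta Q\|_p+\Big|\int_0^t\|(\zeta\circ\Phi_s)R_a\|_p\,\dd s\Big|.
\]
A compact set $\mathcal K\subset D$ is covered by finitely many images of $O_1$ under the group. So there is a compact $\mathcal K_1\subset D$, independent of $M$ and containing $O$, such that
\begin{equation}\label{propagate}
\|\one_{\mathcal K}Q\|_p\le C\|\one_{O_1}Q\|_p+C\sum_k\|\one_{\mathcal K_1}R_{e_k}\|_p,\qquad p=2,3.
\end{equation}

\emph{Step 2: $\one_{\mathcal K}Q\in\Sch_3$.} We have $\|Q\|\le1$ and $\|R_{e_k}\|_3\le C$, so the bounds in this step are uniform in $M$. Multiplying a kernel by a function in $C^\infty(\overline D\times\overline D)$ is a bounded operation on $\Sch_3$, as one sees by expanding that function in a Fourier series. We may thus speak of kernels which are locally in $\Sch_3$.

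Off the diagonal of $O\times\overline D$, Step 1 shows that $\nabla_xq$ is locally the kernel of a bounded operator. There $q$ is locally the kernel of a bounded operator $L^2\to H^1$, hence locally in $\Sch_3$.

Near the diagonal put $g(z,y)=\varphi(z)q(y+z,y)$ for $y\in O_2$, where $\varphi$ is a cutoff with small support, equal to $1$ near $0$. By Step 1 and the previous paragraph, $\nabla_yg$ and $Yz\cdot\nabla_zg$ are locally in $\Sch_3$, as kernels in $(x,y)=(y+z,y)$. Let $\kappa(z)=\int g(z,y)\theta(y)\,\dd y$. Translations in $y$ at fixed $z$ are unitary conjugations, so
\[
\kappa(z)-g(z,y)=\int\theta(y+h)\int_0^1h\cdot\nabla_yg(z,y+sh)\,\dd s\,\dd h
\]
is locally in $\Sch_3$.

Consider the Fourier basis $e^{i(\xi+j)\cdot x}$ of a large square, where $j$ runs over the dual lattice. In this basis the diagonal entries of the kernel $\theta(y)\,Yz\cdot\nabla_zg$ are a fixed multiple of the values of $\widehat{Yz\cdot\nabla\kappa}$ at $\xi+j$. Their $\ell^3$ norm is at most the $\Sch_3$ norm. Integrating in $\xi$ over a cell and varying $Y$, we get $|\xi|\,|\nabla\hat\kappa|\in L^3(\mathbb R^2)$. The Poincar\'e inequality on dyadic annuli then gives a constant $c_M$ with $\hat\kappa-c_M\in L^3(\mathbb R^2)$. By the Kato-Seiler-Simon inequality $\|g_1(-i\nabla)g_2(x)\|_3\le C\|g_1\|_{L^3}\|g_2\|_{L^3}$ \cite[Theorem 4.1]{Si}, we conclude that
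\[
\|\one_{O_1}(Q-c_M)\|_3\le C.
\]
Reading $\one_{O_1}Q\one_{O_1}=(\one_{O_1}Q)(\one_{O_1}Q)^*$ modulo compact operators gives $c_M\in\{0,1\}$. If $c_M=1$ for infinitely many $M$, the strong convergence $Q\to0$ would give $\one_{O_1}\in\Sch_3$, which is false. So $c_M=0$ for large $M$, and \eqref{propagate} gives $\one_{\mathcal K}Q\in\Sch_3$ for every compact $\mathcal K\subset D$.

\emph{Step 3: from $\Sch_3$ to $\Sch_2$.} Take $\zeta\in C_c^\infty(D)$ equal to $1$ near $\mathcal K$. Then $Q\zeta T_a\in\Sch_{3/2}$, while $(1-\zeta)T_a\one_{\mathcal K}$ has a bounded kernel. Hence $QT_a\one_{\mathcal K}\in\Sch_2$, and $\one_{\mathcal K}R_a\in\Sch_2$ by \eqref{Ra}.

The averages of $q$ in $x$ against test functions are in $L^2(\dd y)$. So Step 1 shows that, off the diagonal of $O\times\overline D$, $q$ is a locally square integrable function $q_0$ satisfying
\[
|x-y|\,|\nabla_xq_0|\le C\sum_k|r_{e_k}|.
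\]
We claim that for a.e.\ $y$
\begin{equation}\label{poincare}
\|q_0(\cdot,y)-c(y)\|_{L^2(O_1)}\le C\sum_k\|r_{e_k}(\cdot,y)\|_{L^2(O)},\qquad\text{with }c\in L^2(D).
\end{equation}
For $y\notin O_2$ this is the Poincar\'e inequality on $O_1$. For $y\in O_2$, let $c(y)$ be the mean of $q_0(\cdot,y)$ over a fixed annulus compactly contained in $O\setminus\overline O_2$. Cut off $q_0-c(y)$ across this annulus. Then use the Poincar\'e inequality there, together with Hardy's inequality $\|g\|_{L^2}\le\||x-y|\nabla g\|_{L^2}$, which holds for all $g\in H^1_{loc}(\mathbb R^2\setminus\{y\})$ with bounded support.

Thus $q_0\in L^2(O_1\times D)$. The kernel $\one_{O_1}(x)(q-q_0)$ is supported on the diagonal and defines a compact operator on $L^2$. Such an operator is a compact multiplication operator, so it vanishes. Now $\int\theta(x)q_0(x,\cdot)\,\dd x=Q\theta$, and \eqref{poincare} and \eqref{propagate} give
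\[
\|\one_{\mathcal K}Q\|_2\le C\sum_k\|\one_{\mathcal K_1}R_{e_k}\|_2+C\|Q\theta\|_{L^2}<\infty.
\]
Finally, by \eqref{Ra},
\[
\|\one_{\mathcal K_1}R_{e_k}\|_2\le\|QT_{e_k}\one_{\mathcal K_1}\|_2+2\|QT_{e_k}\|\,\|\one_{\mathcal K_1}Q\|_2\le C\mathscr E^{1/2}+o(1)\mathscr T^{1/2},
\]
because $T_{e_k}\one_{\mathcal K_1}:L^2\to\mathcal Y$ is bounded and $T_{e_k}$ is compact.
\end{proof}

\subsection{A boundary estimate}

Parametrize each boundary component, of length $l$, by arclength $s$ in the direction $\mathbf t$. By Lemma \ref{density}(i) we can fix $a_1,a_2\in\bigcup_MP_MH$ whose boundary vorticities $\alpha=(\alpha_1,\alpha_2)$ are so close in $C^2$ to $(\cos(2\pi s/l),\sin(2\pi s/l))$ that
\[
\alpha'\neq0\quad\text{and}\quad\alpha\cdot\chi'>0\quad\text{on }\partial D,\qquad\text{where }\chi=-\alpha'/|\alpha'|.
\]
Extend $\chi=(\chi_1,\chi_2)$ smoothly to $\overline D$, with $|\chi|\le1$, and constant along the normals near $\partial D$. For $j=1,2$ write $X_j,T_j,\mathsf L_j,R_j$ for the operators attached to $a_j$, and set $Z_j=T_j+T_j^*$. By \eqref{expansion} there are $c_0,d_0>0$ such that, on $\{d<d_0\}$,
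\begin{equation}\label{positive}
w:=-\sum_jX_j\chi_j=(\alpha\cdot\chi')d+O(d^2)\ge c_0d,\qquad-\sum_j\chi_jX_jd=\tfrac12|\alpha'|d^2+O(d^3)\ge0.
\end{equation}
Define $m,\mathsf m:L^2\to L^2(\partial D)$ by $m\omega=\partial_{\mathbf n}\Delta^{-1}\omega$ and $\mathsf m=|\alpha'|^{1/2}m$.

\begin{lemma}\label{rellich}
For $\omega,\tilde\omega\in L^2$,
\begin{align}
\langle Z_j\omega,\tilde\omega\rangle&=\int_{\partial D}\alpha_j'\,m\omega\,m\tilde\omega+O(\|\omega\|_{\mathcal Y^*}\|\tilde\omega\|_{\mathcal Y^*}),\label{rel1}\\
2\sum_j\langle T_j(\chi_j\omega),\omega\rangle&=-\|\mathsf m\omega\|^2_{L^2(\partial D)}+O(\|\omega\|^2_{\mathcal Y^*}).\label{rel2}
\end{align}
\end{lemma}

\begin{proof}
The operators $F_{a_j}$ contribute only to the errors. Let $\psi=\Delta^{-1}\omega$, so that $\|\psi\|_{H^1}\le C\|\omega\|_{\mathcal Y^*}$. The main part of $T_j\omega$ is $Y_j\cdot\nabla\psi$, where $Y_j=-\nabla^\perp\omega_{a_j}$ satisfies $Y_j\cdot\mathbf n=\alpha_j'$. For a smooth field $Y$, integration by parts gives Rellich's identity
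\[
2\int_D\Delta\psi\;Y\cdot\nabla\psi=\int_{\partial D}(Y\cdot\mathbf n)(\partial_{\mathbf n}\psi)^2+O(\|\psi\|_{H^1}^2).
\]
Taking $Y=Y_j$ and polarizing proves \eqref{rel1}.

For \eqref{rel2}, write $\Delta^{-1}(\chi_j\omega)=\chi_j\psi+\psi_j$. Then $\Delta\psi_j=-2\nabla\chi_j\cdot\nabla\psi-\psi\Delta\chi_j$, so $\|\psi_j\|_{H^2}\le C\|\psi\|_{H^1}$. We have
\[
\sum_jY_j\cdot\nabla\Delta^{-1}(\chi_j\omega)=\Big(\sum_j\chi_jY_j\Big)\cdot\nabla\psi+g,\qquad g=\sum_j(\psi\,Y_j\cdot\nabla\chi_j+Y_j\cdot\nabla\psi_j).
\]
Rellich's identity with $Y=\sum_j\chi_jY_j$ gives the main term, since $Y\cdot\mathbf n=-|\alpha'|$. It remains to show that $\|g\|_{\mathcal Y}\le C\|\psi\|_{H^1}$. The $H^1$ bound is clear, and $g|_{\partial D}=-|\alpha'|\,\partial_{\mathbf n}\sum_j\chi_j\psi_j$. Up to terms bounded in $H^1$, the Laplacian of $\sum_j\chi_j\psi_j$ equals $-\nabla|\chi|^2\cdot\nabla\psi$, which vanishes near $\partial D$. So $\sum_j\chi_j\psi_j$ is bounded in $H^3$ near $\partial D$, and $g|_{\partial D}$ is bounded in $H^{3/2}$.
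\end{proof}

For small $\varepsilon>0$ put $\one_+=\one_{\{d>\varepsilon\}}$, $\one_-=1-\one_+$ and $\Xi=\mathsf m^*\mathsf m-\one_+\mathsf m^*\mathsf m\one_+$.

\begin{lemma}\label{cut}
We have $\|\Xi\|_{3/2}+\|\one_-T_j\one_+\|_{3/2}\le C\varepsilon^{1/3}$.
\end{lemma}

\begin{proof}
It suffices to show that both operators satisfy $s_k\le C\min(\sqrt{\varepsilon/k},1/k)$.

Since $m$ maps into $H^{1/2}(\partial D)$, we have $s_k(m)\le Ck^{-1/2}$. The operator $m^*$ is harmonic extension, which is bounded from $L^2(\partial D)$ to $L^2$ of the curves $\{d=\text{const}\}$, uniformly near $\partial D$. So $\|m\one_-\|\le C\sqrt\varepsilon$. The bound for $\Xi=\one_-\mathsf m^*\mathsf m+\one_+\mathsf m^*\mathsf m\one_-$ follows from the inequality $s_{2k}(S_1S_2)\le s_k(S_1)s_k(S_2)$.

The operator $\one_-F_{a_j}$ has bounded rank and norm $O(\sqrt\varepsilon)$. For the main part of $T_j$, let $\|\omega\|_{L^2}\le1$, $\psi=\Delta^{-1}\one_+\omega$ and $\Gamma=\{d=\varepsilon\}$, identified with $\partial D$. As $\psi$ is harmonic in $\{d<\varepsilon\}$ and bounded in $H^2$,
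\[
\int_{d<\varepsilon}|\nabla\psi|^2=\int_\Gamma\psi\,\nabla d\cdot\nabla\psi\le C\|\psi\|_{H^{-1/2}(\Gamma)}.
\]
Moreover $\|\psi\|_{H^{3/2}(\Gamma)}\le C$, and integration along the normals gives $\|\psi\|_{H^{1/2}(\Gamma)}\le C\varepsilon$. Require the Fourier coefficients of $\psi|_\Gamma$ of order at most $k$ to vanish. This imposes $O(k)$ linear conditions on $\omega$, and gives $\|\psi\|_{H^{-1/2}(\Gamma)}\le C\min(\varepsilon/k,1/k^2)$. The min-max principle concludes the proof.
\end{proof}

\begin{proposition}\label{boundary}
For all large $M$, $\mathscr T$ and $\mathscr E$ are finite and $\mathscr T\le C\mathscr E$.
\end{proposition}

\begin{proof}
\emph{Step 1: a trace identity.} Let $\rho(x)=\int_Dq(x,y)^2\,\dd y$. It is locally integrable by Proposition \ref{interior}, and $\mathscr T=\int_Dd(x)\rho(x)\,\dd x$. Let $\varphi\in C_c^\infty(D)$ and let $\Phi_t$ be the flow of $a_j$. Then
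\[
\int(\varphi\circ\Phi_{-t})\rho=\iint\varphi(x)\,q(\Phi_tx,\Phi_ty)^2\,\dd x\,\dd y.
\]
By \eqref{comm} and Proposition \ref{interior} we may differentiate at $t=0$. Since $R_jQ=(1-Q)T_j^*Q$, we obtain
\[
-\int\rho\,X_j\varphi=2\Tr(Q\varphi R_jQ)=2\Tr(QT_j\varphi Q)-\Tr(Q\varphi QZ_j).
\]
Each operator here contains two Hilbert-Schmidt factors.

Take $\varphi=\chi_j\eta(d)$, with $\eta$ smooth, nondecreasing, zero near $0$ and equal to $1$ on $[d_0/2,\infty)$, and sum over $j$. By \eqref{positive} the term containing the derivative of $\eta$ is nonnegative. Dropping it and letting $\eta\to\one_{(\varepsilon,\infty)}$, we get
\begin{equation}\label{trace}
\int_{d>\varepsilon}w\rho\le2\sum_j\Tr(QT_j\chi_j\one_+Q)-\sum_j\Tr(\chi_j\one_+QZ_jQ\one_+).
\end{equation}

\emph{Step 2: the boundary terms cancel.} Let $n_\varepsilon=\int_{d>\varepsilon}\rho$, so that $\|\one_+Q\|_p\le n_\varepsilon^{1/p}$ for $p\ge2$. In the first sum of \eqref{trace} write $QT_j=Q\one_+T_j+Q\one_-T_j$. By \eqref{rel2}, Lemma \ref{cut} and H\"older's inequality, this sum, including its factor $2$, is at most
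\[
-\|\mathsf m\one_+Q\|_2^2+C\|\Lambda\one_+Q\|_2^2+C(\varepsilon n_\varepsilon)^{1/3}.
\]
For the second sum, let $k(s,x)$ be the kernel of the Hilbert-Schmidt operator $mQ\one_+$. By \eqref{rel1}, the sum equals
\[
\int_{\partial D}\int_D\alpha'(s)\cdot\chi(x)\,k(s,x)^2\,\dd x\,\dd s+O(\|\Lambda Q\one_+\|_2^2).
\]
Since $|\chi|\le1$, the modulus of the integral is at most
\[
\|\mathsf mQ\one_+\|_2^2=\|\mathsf m\one_+Q\one_+\|_2^2+\Tr(\one_+Q\,\Xi\,Q\one_+)\le\|\mathsf m\one_+Q\|_2^2+C(\varepsilon n_\varepsilon)^{1/3}.
\]
The two terms $\|\mathsf m\one_+Q\|_2^2$ cancel. With $\mathscr T_\varepsilon=\int_{d>\varepsilon}d(x)\rho(x)\,\dd x\ge\varepsilon n_\varepsilon$, \eqref{positive} now gives
\begin{equation}\label{key}
\mathscr T_\varepsilon\le C\Big(\int_{d\ge d_0}\rho+(\varepsilon n_\varepsilon)^{1/3}+\|\Lambda\one_+Q\|_2^2+\|\Lambda Q\one_+\|_2^2\Big).
\end{equation}

\emph{Step 3: the limit $\varepsilon\to0$, for fixed $M$.} Each of the last two terms of \eqref{key} is at most $\|\Lambda\|_3^2\|\one_+Q\|_6^2\le Cn_\varepsilon^{1/3}$. Hence $n_\varepsilon=O(\varepsilon^{-3/2})$, which implies $dQ\in\Sch_2$. Hardy's inequality in $H_0^1$ gives
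\[
\|\omega\|_{\mathcal Y^*}\le C\|d\,\omega\|_{L^2}+C\|\omega\|_{(H^2)^*},
\]
and the embedding $H^2\subset L^2$ is Hilbert-Schmidt. Therefore $\mathscr E<\infty$ and $\|\Lambda\one_-Q\|_2\to0$, so the last two terms of \eqref{key} tend to $\mathscr E$.

Now \eqref{key} reads $\mathscr T_\varepsilon\le O(1)+C\mathscr T_\varepsilon^{1/3}$. Thus $\mathscr T<\infty$, and $\varepsilon n_\varepsilon\to0$ by dominated convergence. Passing to the limit and using Proposition \ref{interior}, we find $\mathscr T\le C\mathscr E+o(1)\mathscr T$.
\end{proof}

\subsection{Proof of Theorem \ref{thmS}}

We show that $\mathscr E$ is much smaller than $\mathscr T$. The difficulty is that elements of $\mathcal Y$ need not vanish on $\partial D$. We produce their boundary values with the groups $e^{t\mathsf L_j}$.

For smooth $g$ we have $(\mathsf L_jg)|_{\partial D}=\alpha_j'\,mg+(F_{a_j}g)|_{\partial D}$, and this map is bounded from $H^1$ to $H^{3/2}(\partial D)$. The same is true of $g\mapsto(\mathsf L_j^2g)|_{\partial D}$. Indeed, if $\psi=\Delta^{-1}g$, then $X_j\psi$ and its normal derivative vanish on $\partial D$ by \eqref{expansion}. Hence $m(X_jg)=-m([\Delta,X_j]\psi)$, and $\|[\Delta,X_j]\psi\|_{H^1}\le C\|g\|_{H^1}$. By Taylor's formula and density, for $g_1,g_2\in H^1_0$,
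\[
t^{-1}\sum_j(e^{t\mathsf L_j}g_j)|_{\partial D}=\sum_j\alpha_j'\,mg_j+\sum_j(F_{a_j}g_j)|_{\partial D}+O\Big(t\sum_j\|g_j\|_{H^1}\Big)\quad\text{in }H^{3/2}(\partial D).
\]
The trace theorem in $H^3$ shows that $m:H_0^1\to H^{3/2}(\partial D)$ is onto. As $\alpha'\ne0$, the first sum on the right defines a surjective map. So, for a fixed small $t>0$, the left side has a bounded right inverse modulo finite rank. It follows that every $g\in\mathcal Y$ can be written as
\[
g=S_0g+e^{t\mathsf L_1}S_1g+e^{t\mathsf L_2}S_2g+S_3g,
\]
where $S_0,S_1,S_2:\mathcal Y\to H^1_0$ are bounded, $S_3:\mathcal Y\to\mathcal Y$ is bounded with finite rank, and none of them depends on $M$. Lemma \ref{invariance} gives $Qe^{t\mathsf L_j}=Qe^{t\mathsf L_j}Q$. With \eqref{fixed} we deduce
\[
\mathscr E\le C\|Q\|^2_{L_{HS}(H^1_0,L^2)}+o(1)\mathscr E.
\]
Multiplication by $d^{-1/2}$ is compact from $H^1_0$ to $L^2$, by Hardy's inequality. Given $\delta>0$, it has norm at most $\delta$ on a closed subspace of finite codimension. Write $Q=(Qd^{1/2})d^{-1/2}$ on this subspace, and use \eqref{fixed} on its orthogonal complement. By Proposition \ref{boundary},
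\[
\mathscr E\le C\delta^2\mathscr T+o(1)\mathscr E\le(C\delta^2+o(1))\,\mathscr E.
\]
Choose $\delta$ small and then $M$ large. Since $\mathscr E<\infty$, we get $\mathscr E=0$, that is $Q=0$. \qed

\section{Ergodic results}\label{ergodic}

\subsection{A criterion for mixing}

Assume (G1) and (G2). By Lemma \ref{tail}, the constant
\[
L=1+\int_0^\infty F(s)\,\dd s
\]
is bounded in terms of the parameters of Theorem \ref{thmA}. A \emph{coupling} from $(x,y)$ is a pair of processes $(u,v)$ distributed as the solutions starting at $x$ and $y$. The functional $I$ always refers to $u$. All the couplings below are measurable in $(x,y)$; for maximal couplings see \cite[Section 1.2]{KuS}.

\begin{proposition}\label{criterion}
Equation \eqref{NSabs} is mixing if the following conditions hold.
\begin{itemize}
\item[\bf(C1)] There are $C$ and $r_*\in(0,1)$ such that, for $x\in\mathbb B$ and $r=\|x-y\|_H\le r_*$, there are a coupling on $[0,1]$ and an event $\mathcal G$ on which $\sup_{[0,1]}\|u-v\|_H\le r^{1/4}$, with
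\[
\Pp(\mathcal G^c)\le\pi(r):=Cr^{1/4}+F(\tfrac12\log\tfrac1r),\qquad\E\big[\one_{\mathcal G}e^{-I(1)}\|u(1)-v(1)\|_H^2\big]\le e^{-L}r^2.
\]
\item[\bf(C2)] For every $\delta>0$ there are $t_*,p_*>0$ such that, for $\|x\|_H,\|y\|_H\le2R$, there is a coupling on $[0,t_*]$ with
\[
\Pp\big(u(t_*)\in\mathbb B,\ \|u(t_*)-v(t_*)\|_H\le\delta\big)\ge p_*.
\]
\end{itemize}
\end{proposition}

\begin{proof}
We concatenate these couplings with periods during which both solutions are driven by the same noise. By the strong Markov property, the result is again a coupling.

\emph{Step 1: one attempt.} Let $\delta\le r_*^4$, $x\in\mathbb B$, $\|x-y\|_H\le\delta$ and $\tau_0=0$. In the $k$th block we apply (C1) on $[\tau_{k-1},\tau_{k-1}+1]$, with event $\mathcal G_k$. We then use the same noise on $J_k=[\tau_{k-1}+1,\tau_k]$, where $\tau_k$ is the first time $t\ge\tau_{k-1}+1$ with $u(t)\in\mathbb B$. The attempt \emph{fails}, and is stopped at $\tau_k$, unless $\mathcal G_k$ occurs and
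\begin{gather}
\tau_k+I(\tau_k)\le(L-\tfrac12)k+\tfrac12\log\tfrac1\delta,\label{good1}\\
\sup_{t\in J_k}e^{kL-I(t)}\|u(t)-v(t)\|_H^2\le\delta e^{k/4}.\label{good2}
\end{gather}
These inequalities give $\|u-v\|_H^2\le\delta^{1/2}e^{-k/4-\tau_k}$ on $J_k$, so (C1) applies in the next block. In an attempt that never fails,
\begin{equation}\label{success}
\|u(t)-v(t)\|_H\le Ce^{-t/8}\qquad\text{for all }t\ge0.
\end{equation}

Let $\kappa\le\infty$ be the index of the failing block. Failure in block $k$ through $\mathcal G_k^c$ has probability at most $\pi(\delta^{1/4}e^{-(k-1)/8})$. Set the process in \eqref{good2} equal to zero once some $\mathcal G_k^c$ has occurred or the attempt has been stopped. By (C1) and \eqref{FP}, it is a supermartingale along $\bigcup_kJ_k$, with mean at most $\delta^2$. So failure in block $k$ through \eqref{good2}, with $\mathcal G_k$ occurring, has probability at most $\delta e^{-k/4}$.

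Conditionally on the past, each increment of $\tau_k+I(\tau_k)$ has tail at most $F$. This sequence is therefore dominated by a random walk $S_k$ whose increments have tail $F$ and mean $L-1$. By the law of large numbers, the probability that \eqref{good1} ever fails tends to $0$ with $\delta$. Moreover
\[
\Pp\big(S_k>(L-\tfrac12)k\text{ for some }k\ge n\big)
\]
is $O(n^{1-q})$ if the increments have a moment of order $q>1$ \cite{BK}, and is $O(\exp(-cn^{1-\gamma}))$ if their tail has that form \cite{Na}. By Lemma \ref{tail}, we can fix $\delta$ such that, uniformly in $(x,y)$,
\[
\Pp(\kappa<\infty)\le\tfrac12,\qquad\Pp(n<\kappa<\infty)\le C\varrho(n).
\]
Here and below, the constant $c$ in $\varrho$ may decrease from line to line. We have $\tau_{\kappa-1}\le L\kappa+C$, and the lengths of the blocks have exponential tails by \eqref{return}. Hence $\Pp(\kappa<\infty,\ \tau_\kappa>t)\le C\varrho(t)$.

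\emph{Step 2: restarting.} From an arbitrary pair $(x,y)$, use the same noise until $\|u\|_H^2+\|v\|_H^2\le4R^2$, and then apply (C2). Repeat until the event in (C2) occurs. As in \eqref{return}, the waiting times have exponential moments, and each round succeeds with probability at least $p_*$. The total duration $\vartheta$ thus satisfies $\E e^{c\vartheta}\le C(1+\|x\|_H^2+\|y\|_H^2)$ for small $c$. At time $\vartheta$ we begin an attempt, and after each failure we repeat the procedure.

Let $\ell\le\infty$ be the time from the start of one attempt to the start of the next. Applying \eqref{energy} block by block gives $\E[\|v(\tau_\kappa)\|_H^2;\kappa\le t]\le C(1+t)$. Since $\kappa\le\tau_\kappa$,
\[
\Pp(\ell<\infty)\le\tfrac12,\qquad\Pp(2t<\ell<\infty)\le C\varrho(t)+C(1+t)e^{-ct}.
\]
Almost surely some attempt never fails. Its starting time $\Theta$ satisfies
\[
\Pp(\Theta>t)\le C(1+\|x\|_H^2+\|y\|_H^2)\varrho(t).
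\]
In the polynomial case this holds because the $i$th cycle is finite and longer than $t/(4i^2)$ with probability at most $C2^{-i}i^{2p}t^{-p}$. In the other cases it follows from the subadditivity of $t^{1-\gamma}$ and the bound $\E[\exp(c\ell^{1-\gamma});\ell<\infty]\le\frac34$, valid for small $c$.

By \eqref{success}, $\|P_t^*\delta_x-P_t^*\delta_y\|_*\le2\Pp(\Theta>t/2)+Ce^{-t/16}$. Integrating in $y$ against any invariant measure gives the estimate of Definition \ref{defmix}, and with it uniqueness.
\end{proof}

\subsection{The effectively elliptic setting}

\begin{proof}[Proof of Theorem \ref{thmA}]
Choose $N=\bar N$ with $\nu\lambda_N>\max\{L,\,8(L_G^2+b_0/(a_0\nu))\}$. Let $\tilde v$ solve the nudged equation from $y$, with the nudging switched off at the first time $\varsigma$ when $\|u-\tilde v\|_H$ reaches a given level. By (G3), $\tilde v$ solves \eqref{NSabs} with $W$ replaced by $W+\int_0^\cdot h\,\dd t$, where
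\[
h=\tfrac12\nu\lambda_N\,g(\tilde v)P_N(u-\tilde v)\one_{t<\varsigma}
\]
is bounded. On a bounded time interval, let $\mathbb Q$ be the Girsanov measure under which the shifted process is a Wiener process.

For (C1) take the level $r^{1/4}$. By Pinsker's inequality, the law of $\tilde v$ on $[0,1]$ is within $Cr^{1/4}$ in total variation of the law of the solution from $y$. A maximal coupling gives a process $v$ with the latter law and $\Pp(v\ne\tilde v)\le Cr^{1/4}$. By \eqref{FP},
\[
\Pp(\varsigma\le1)\le\Pp\Big(\sup_{t\le\varsigma}e^{-I(t)}\|u-\tilde v\|_H^2\ge r\Big)+\Pp\big(e^{I(1)}>r^{-1/2}\big)\le r+F(\tfrac12\log\tfrac1r).
\]
So (C1) holds with $\mathcal G=\{\varsigma>1,\ v=\tilde v\}$, again by \eqref{FP}.

For (C2), first let the nudging run without stopping. If $t_*$ is large, the events
\[
I(t_*)\le8\,\E I(t_*),\qquad\sup_te^{\nu\lambda_Nt-I(t)}\|u-\tilde v\|_H^2\le8(4R)^2,\qquad u(t_*)\in\mathbb B
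\]
hold together with probability at least $\frac12$. By \eqref{energy}, $\E I(t_*)\le(L_G^2+b_0/(a_0\nu))t_*+C$. On these events, therefore, $\|u(t_*)-\tilde v(t_*)\|_H\le\delta$ if $t_*$ is large enough. Also $\sup_{[0,t_*]}\|u-\tilde v\|_H$ is less than a constant, which we take as the stopping level.

Since $\E[\dd\Pp/\dd\mathbb Q]\le C$, there is $C_1\ge1$ such that the event $\Omega_1$ on which, in addition, $\dd\Pp/\dd\mathbb Q\le C_1$ has probability at least $\frac14$. The marginals of the measure $C_1^{-1}\Pp(\{(u,\tilde v)\in\cdot\}\cap\Omega_1)$ are dominated by the laws of the two solutions. Adding the normalized product of the two remainders gives a coupling, and (C2) holds with $p_*=1/(4C_1)$. Proposition \ref{criterion} applies.
\end{proof}

\subsection{The hypoelliptic setting}

We now assume the hypotheses of Theorem \ref{thmB}, with $N_D$ from Theorem \ref{thmS}. Put
\[
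z(t)=e^{\sigma\beta(t)-\sigma^2t/2},\qquad\zeta(t)=\int_0^te^{-\nu(t-s)A}z(s)^{-1}\big(f\,\dd s+\Sigma\,\dd W(s)\big).
\]
Almost surely $\zeta\in C([0,T];V)\cap L^2(0,T;\mathcal D(A))$. By It\^o's formula, $u=z(\zeta+\bar u)$, where
\begin{equation}\label{pathwise}
\partial_t\bar u+\nu A\bar u+zB(\zeta+\bar u,\zeta+\bar u)=0,\qquad\bar u(0)=x.
\end{equation}
We apply to \eqref{pathwise} the classical two-dimensional theory \cite{Te}, \cite[Chapter 2]{KuS}, which is unaffected by the bounded factor $z$. It gives the following facts.
\begin{itemize}
\item We have $u\in C((0,T];V)\cap L^2_{loc}((0,T];\mathcal D(A))$. For each realization of the noise, $\|u(T)\|_V$ is bounded when $x$ ranges over a bounded set.
\item The map $(x,\zeta)\mapsto u$ is smooth from $H\times C([0,T];V)$ to $C([0,T];H)$, with derivatives bounded on bounded sets.
\item The derivative $J=D_xu(T)$ is compact. Two solutions with the same noise satisfy
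\begin{equation}\label{lip}
\|u(t)-v(t)\|_H^2\le z(t)^2e^{I(t)}\|x-y\|_H^2,\qquad\text{so that}\qquad\|J\|^2\le z(T)^2e^{I(T)}.
\end{equation}
\end{itemize}
Let $\mathcal J_{s,t}$ be the propagator of the linear equation $\partial_tv+\nu Av+\tilde B(u,v)=0$. The derivative of $u(T)$ with respect to $W$ in the Cameron-Martin direction $h\in L^2(0,T;U)$ is
\[
\mathcal Ah=\int_0^T\frac{z(T)}{z(s)}\,\mathcal J_{s,T}\Sigma h(s)\,\dd s.
\]

\begin{lemma}\label{dense}
For every $x\in H$ and $T>0$, the range of $\mathcal A$ is almost surely dense in $H$.
\end{lemma}

\begin{proof}
On each $[t_1,t_2]\subset(0,T)$, $u$ is an $H$-valued semimartingale with drift in $L^2(t_1,t_2;H)$. Let $\Delta_iu$ be its increments over a dyadic partition $(s_i)$. Almost surely, along a subsequence of partitions,
\begin{equation}\label{qv}
\sum_i\langle\ell(s_i),\Delta_iu\rangle^2\to\int_{t_1}^{t_2}\big(\|\Sigma^*\ell\|_U^2+\sigma^2\langle\ell,u\rangle^2\big)\,\dd t
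\end{equation}
for all dyadic $t_1,t_2$ and all $\ell\in C([t_1,t_2];H)$ simultaneously. Indeed, this holds for a countable family of step functions approximating every such $\ell$ uniformly, and $\sum_i\|\Delta_iu\|_H^2$ stays bounded. We fix such a realization.

Let $\phi_T\perp\operatorname{Im}\mathcal A$ and $\phi(t)=\mathcal J_{t,T}^*\phi_T$. Then $\phi(t)\perp\operatorname{Im}\Sigma$ for all $t$, and
\[
\partial_t\phi=\nu A\phi+\tilde B(u,\cdot)^*\phi,\qquad\tilde B(u,\cdot)^*\phi=-\Pi\big((\nabla\phi+\nabla\phi^{\sf T})u\big).
\]
Locally on $(0,T)$, $u$ is bounded in $V$ and H\"older continuous in $H$ with any exponent below $\frac12$. Hence $u\in C^{0.3}_{loc}(0,T;L^3)$. Since $\mathcal D(A^{5/6})\subset W^{1,6}$, the lower order term is $C^{0.3}_{loc}$ in time with values in $L(\mathcal D(A^{5/6}),H)$. Maximal H\"older regularity \cite[Section 6.1]{Lu} and interpolation give
\[
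\phi\in C^{0.3}_{loc}(0,T;\mathcal D(A))\cap C^{1.3}_{loc}(0,T;H)\subset C_{loc}^{0.54}(0,T;\mathcal D(A^{0.76})).
\]

Suppose that $b\in H\cap C^\infty(\overline D)$ satisfies $\langle\phi(t),b\rangle=0$ on $(0,T)$. The field $b$ need not vanish on $\partial D$, but it belongs to $\mathcal D(A^{0.24})$ \cite{FM}. Differentiating in time, with $\ell=\tilde B(b,\cdot)^*\phi$, we get
\[
\langle\ell(t),u(t)\rangle=-\nu\langle A^{0.76}\phi(t),A^{0.24}b\rangle.
\]
Both the right side and $\ell:(0,T)\to H$ are locally H\"older continuous with exponent $0.54>\frac12$. So $\langle\ell(s_i),\Delta_iu\rangle=O(|s_{i+1}-s_i|^{0.54})$, and the limit in \eqref{qv} is zero. Hence $\Sigma^*\ell=0$, which gives $\langle\phi(t),\tilde B(a,b)\rangle=\langle\ell(t),a\rangle=0$ for all $a\in P_{N_D}H$.

By induction, $\phi(t)\perp\mathcal S_{N_D}$. Theorem \ref{thmS} gives $\phi=0$ on $(0,T)$, and $\phi_T=0$ by continuity.
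\end{proof}

Take $T=\frac12$ and an orthonormal basis $(h_k)$ of $L^2(0,T;U)$. Let $\xi\in\mathbb R^n$ be the standard Gaussian vector with components $\int_0^T\langle h_k,\dd W\rangle$, $k\le n$. Given $\beta$, the process $\zeta$ is the sum of a linear function of $\xi$ and a remainder independent of $\xi$. So the solution is a function $\mathcal U(x,\xi,\varpi)$, smooth in $(x,\xi)$, where $\varpi$ consists of $\beta$ and this remainder and is independent of $\xi$. Let $\mathcal A_n=D_\xi\,\mathcal U(T)$, which is the restriction of $\mathcal A$ to the span of $h_1,\dots,h_n$. Set
\[
\mathcal R_n=(1+n\mathcal A_n\mathcal A_n^*)^{-1},\qquad\Psi_n=n\mathcal A_n^*\mathcal R_nJ,\qquad\epsilon_n(x)=\|J^*\mathcal R_nJ\|.
\]
Then
\begin{equation}\label{residual}
J-\mathcal A_n\Psi_n=\mathcal R_nJ,\qquad\|\mathcal R_nJ\|^2\le\epsilon_n(x)\le\|J\|^2.
\end{equation}
The operators $\mathcal R_n$ decrease in $n$, and by Lemma \ref{dense} they tend strongly to $0$, almost surely. Since $J$ is compact, $\epsilon_n(x)\downarrow0$ almost surely. The functions $x\mapsto\E\min(1,\epsilon_n(x))$ are continuous, so by Dini's theorem they tend to $0$ uniformly on compact subsets of $H$.

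\begin{proof}[Proof of Theorem \ref{thmB}]
We check the conditions of Proposition \ref{criterion}.

\emph{Condition (C1).} Use the same noise on $[0,\frac12]$. Let $x_1,y_1$ be the two positions at time $\frac12$, and $r_1=\|x_1-y_1\|_H$. Describe the noise on $[\frac12,1]$ by $(\xi,\varpi)$. Given $\varepsilon\in(0,1)$, choose in this order:
\begin{itemize}
\item a compact $\mathcal K\subset H$ with $\Pp(x_1\notin\mathcal K)\le\varepsilon$ for all $x\in\mathbb B$;
\item an integer $n$ such that $\Pp(\epsilon_n>\varepsilon)\le\varepsilon$ at every point of $\mathcal K$;
\item a cutoff $\eta\in C_c^\infty(\mathbb R^n;[0,1])$ with $\Pp(\eta(\xi)\ne1)\le\varepsilon$;
\item a set $\Omega_0$ of values of $\varpi$, of probability at least $1-\varepsilon$, on which the first two derivatives of $\mathcal U$ are bounded by a constant in the $1$-neighbourhood of $\mathcal K\times\operatorname{supp}\eta$.
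\end{itemize}
If $x_1\in\mathcal K$, $\varpi\in\Omega_0$ and $r_1\le r^{1/2}$, drive the second solution with $\xi$ replaced by
\[
\xi-\eta(\xi)\,\Psi_n(x_1,\xi,\varpi)(y_1-x_1).
\]
Otherwise leave the noise unchanged. Call the resulting process $\tilde v$.

This map of $\xi$ is $Cr^{1/2}$-close to the identity in $C^1$, and equals the identity outside $\operatorname{supp}\eta$. For small $r$ it is a diffeomorphism, and it changes the Gaussian law by at most $Cr^{1/2}$ in total variation. So there is a process $v$ with the law of the solution from $y$ and $\Pp(v\ne\tilde v)\le Cr^{1/2}$.

When the replacement is made, Taylor's formula and \eqref{residual} give
\[
\tilde v(1)-u(1)=\big((1-\eta)J+\eta\mathcal R_nJ\big)(y_1-x_1)+O(r_1^2).
\]
For small $r$ the remainder is at most $\sqrt\varepsilon\,r_1$, and $\Pp(r_1>r^{1/2})\le\varepsilon$. Let $\bar z=\sup_{[0,1]}z$. By \eqref{lip} and \eqref{residual}, the quantity $e^{-I(1)}\|u(1)-\tilde v(1)\|_H^2$ is always at most $4\bar z^2r^2$. Outside an event of probability at most $5\varepsilon$, it is at most $4\varepsilon\bar z^2r^2$. Its expectation is therefore at most $C_\sigma\sqrt\varepsilon\,r^2$, and we fix $\varepsilon$ with $C_\sigma\sqrt\varepsilon\le e^{-L}$.

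Finally, $\sup_{[0,1]}\|u-\tilde v\|_H\le C\bar ze^{I(1)/2}r$. This exceeds $r^{1/4}$ with probability at most $F(\frac12\log\frac1r)+Cr^{1/2}$. Thus (C1) holds with $\mathcal G=\{v=\tilde v,\ \sup_{[0,1]}\|u-\tilde v\|_H\le r^{1/4}\}$.

\emph{Condition (C2).} We may assume $\delta\le R$. Choose $t_*$ with $2Re^{|\sigma|-\nu\lambda_1t_*}<\delta/4$, and use the same noise for both solutions. Given $\beta$, the process $\zeta$ is Gaussian in $C([0,t_*];V)$. Its mean lies in its Cameron-Martin space because $f\in\operatorname{Im}\Sigma$. Hence the event
\[
\Big\{\sup_{[0,t_*]}|\beta|\le1,\ \ \sup_{[0,t_*]}\|\zeta\|_V\le\varepsilon\Big\}
\]
has positive probability for every $\varepsilon>0$. On this event $z\le e^{|\sigma|}$. For small $\varepsilon$, the energy estimate for \eqref{pathwise} then gives $\|u(t_*)\|_H\le\delta/2$ for every $\|x\|_H\le2R$. This proves (C2).
\end{proof}

\section{Final remarks}\label{final}

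The natural common extension of Theorems \ref{thmA} and \ref{thmB} would allow $\bar N=N_D$ for every $G$ satisfying (G1)--(G3) and every $f\in V^*$. We have not proved this. The form of the noise in \eqref{NSlin} is used to make the solution a smooth function of the Wiener path, which is not available for a general Lipschitz $G$.

The condition $f\in\operatorname{Im}\Sigma$ is used for (C2). Theorem \ref{thmS} does not by itself replace it by approximate controllability of the nonlinear system. The reason is that the fields in $\mathcal S_M$ may slip along the boundary, whereas the saturating sets discussed in \cite{PR} are required to generate a dense subspace within $\mathcal D(A)$.

The integer $N_D$ is obtained by compactness and is not explicit. We do not claim that the rates for unbounded $G$ are optimal, and we do not treat the range $2\nu\lambda_1\le\tilde K_3^2$.

\appendix

\section{A priori estimates}\label{appA}

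\begin{proof}[Proof of Lemma \ref{tail}]
Let $x\in\mathbb B$ and $Y=1+\|u\|_H^2+\varepsilon\int_0^t\|u\|_V^2\,\dd s$, with $\varepsilon>0$ small. By It\^o's formula, $Y$ has drift at most
\[
\mathfrak b=-2(\nu-\varepsilon)\lambda_1\|u\|_H^2+\|G(u)\|_{L_{HS}}^2+C_\varepsilon,
\]
and its quadratic variation has density at most $4\|u\|_H^2\|G(u)\|^2_{L_{HS}}$. By \eqref{return}, for a small $c>0$ and $t\le cs$,
\begin{equation}\label{split}
\Pp(\tau+I(\tau)>s)\le\Pp(\tau>t)+\Pp(Y(t)>cs)\le Ce^{-ct}+\Pp(Y(t)>cs).
\end{equation}

Under (G2)(iii), the drift of $Y^q$ is at most $qY^{q-1}\big(\mathfrak b+2(q-1)\|G(u)\|_{L_{HS}}^2\big)$. The condition on $q$ means that $(2q-1)\tilde K_3^2<2\nu\lambda_1$, so for small $\varepsilon$ this drift is at most $CY^{q-1}$. Localization and Jensen's inequality give $\E Y(t)^q\le C(1+t)^q$. Take $t=\log^2s$ in \eqref{split}. The logarithmic loss is harmless because the range of $q$ is open.

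Under (G2)(i) or (ii), let $\Phi(Y)=\exp(\varepsilon Y^{1-\gamma})$. Then $\Phi''\le\varepsilon Y^{-\gamma}\Phi'$, while $\|G(u)\|_{L_{HS}}^2\le CY^\gamma$. For small $\varepsilon$ the drift of $\Phi(Y)$ is at most $\Phi'(Y)(\mathfrak b+C\varepsilon\|u\|_H^2)\le C\Phi(Y)$. So $\E\Phi(Y(t))\le Ce^{Ct}$. Take for $t$ a small multiple of $s^{1-\gamma}$ in \eqref{split}.
\end{proof}

\section{Proof of Lemma \ref{invariance}}\label{appB}

We show that the elements of $\mathcal N_M$ are analytic vectors for $\mathsf L_a$, in the sense of Nelson \cite{Ne}. The boundary need not be analytic, because $a$ vanishes on it.

A Stokes eigenfunction, with pressure $p_k$, satisfies $e_k=\lambda_k^{-1}\nabla p_k-\lambda_k^{-1}\Delta e_k$. Both terms are smooth on $\overline D$. The first is harmonic. The second solves the Helmholtz equation, so it becomes harmonic in three variables after multiplication by $\exp(\sqrt{\lambda_k}\,x_3)$. Consequently each derivative $g$ of a component of $e_k$, of any order, extends holomorphically to the complex ball of radius $c\,d(x)$ around each $x\in D$. Here $c$ is an absolute constant, and the extension is bounded uniformly in $x$.

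On this ball $|a|\le Cd(x)$, since $\nabla a$ is bounded there and $|a(x)|\le Cd(x)$. So there is $t_0>0$, independent of $x$, such that the flow $\Phi_t(x)$ stays in the concentric ball of half the radius for complex $|t|<t_0$. By the variational equations, all the $x$-derivatives of $\Phi_t$ and of $g\circ\Phi_t$ are bounded uniformly on $D$. Hence $\Phi_t$ and $g\circ\Phi_t$ are analytic in $t$ near $0$, with values in every $C^k(\overline D)$.

Let $\mathcal O$ be the set of $g\in C^\infty(\overline D)$ such that, for each $k$, the map $t\mapsto e^{tX_a}g$ is analytic near $0$ with values in $H^k$. It is an algebra which contains $\Aff$ and the components of the eigenfunctions. It is stable under differentiation, by the chain rule. The operators
\[
e^{tX_a}\Delta e^{-tX_a}:H^{k+2}\cap H_0^1\to H^k
\]
depend analytically on $t$ and are invertible at $t=0$. So $\mathcal O$ is stable under $\Delta^{-1}$. For the same reason, and because $\Phi_t$ fixes $\partial D$, it contains the harmonic measures $h_i$. In view of \eqref{La}, the kernel of $F_a$ lies in $\mathcal O\otimes\mathcal O$, we have $\mathcal N_M\subset\mathcal O$, and $T(t)=e^{tX_a}T_ae^{-tX_a}$ is analytic near $0$ with values in $L(L^2)$.

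Let $g\in\mathcal N_M$. The function $\omega(s,t)=e^{(s-t)X_a}e^{t\mathsf L_a}g$ solves
\[
\partial_t\omega=T(s-t)\omega,\qquad\omega(s,0)=e^{sX_a}g.
\]
This is a linear differential equation in $L^2$ with analytic data, so $\omega$ is analytic near $(0,0)$. Therefore $e^{t\mathsf L_a}g=\omega(t,t)$ is analytic near $t=0$, and on all of $\mathbb R$ by the group property. Its derivatives at $0$ are the functions $\mathsf L_a^kg\in\mathcal N_M$. Hence $Qe^{t\mathsf L_a}g=0$ for all $t$, and the lemma follows by density. \qed

\end{document}
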